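\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}\newcommand{\cE}{\mathcal E}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}\newcommand{\cU}{\mathcal U}\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}\newcommand{\cT}{\mathcal T}\newcommand{\cS}{\mathcal S}\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bu}{\mathbf u}\newcommand{\br}{\mathbf r}
\newcommand{\sv}{\mathsf v}\newcommand{\sw}{\mathsf w}
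\newcommand{\les}{\lesssim}\newcommand{\eps}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\ta}{\theta}
\newcommand{\ind}{\mathbf 1}\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Cubic NLS on $\T^3$ with logarithmic smoothing]{Global Gibbs dynamics for the three-dimensional cubic Schr\"odinger equation with logarithmic smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gibbs measure problem for the cubic Schr\"odinger equation on $\T^3$ is critical for the probabilistic scaling. We solve it when the renormalized nonlinearity is smoothed by a fixed power of the logarithm of the frequency, and in particular when it is smoothed by any positive power of the frequency. We construct the Gibbs measure, which is singular with respect to the Gaussian free field when the smoothing is weak. We then show that the truncated solutions converge almost surely, globally in time, to a flow that preserves this measure. The proof uses no expansion of the solution. Its main step is a bound on the linearized flow, uniform in the truncation, obtained by integrating by parts in the Gibbs measure along trajectories.
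\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Bourgain \cite{Bo94,Bo96} proved that the Gibbs measure of the defocusing cubic nonlinear Schr\"odinger equation (NLS) is invariant on $\T$ and $\T^2$. In the renormalized form of \cite{Bo96}, the equation is
\begin{equation}\label{NLS}
i\partial_tu=(1-\Delta)u+\cN(u),\qquad \cN(u)=\Big(|u|^2-2\int|u|^2dx\Big)u,
\end{equation}
where $dx$ has total mass one. On $\T^3$ the Gibbs measure is the complex $\Phi^4_3$-measure, and the construction of strong solutions on its support is a well-known open problem; see \cite{DNY3,BDNY}. There are two obstacles. The regularity $-\frac12$ of the data is exactly the probabilistic scaling exponent of Deng-Nahmod-Yue \cite{DNY1,DNY2}, and the measure is singular with respect to the Gaussian free field.

For wave equations only the second obstacle is present. Bringmann \cite{Br} treated Hartree nonlinearities with any positive smoothing, and Bringmann-Deng-Nahmod-Yue \cite{BDNY} treated the cubic equation. Our starting point is the work of Liu-Tzvetkov-Wang \cite{LTW}, continued by Liu \cite{Liu}. It constructs wave dynamics for the fractional $\Phi^4_3$-measures of every order $\alpha>1$, where $\alpha=1$ corresponds to $\Phi^4_3$. These proofs use the smoothing of the wave propagator and an explicit expansion of the solution.

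Much less is known for Schr\"odinger equations on $\T^3$. For the Hartree nonlinearity $(V*|u|^2)u$ with $|\widehat V(n)|\les\jb n^{-\beta}$, invariance was proved by Bourgain \cite{Bo97} for $\beta>2$, and by Deng-Nahmod-Yue \cite{DNY3} for $\beta>\beta_0$ with some $\beta_0$ slightly below $1$. The latter is the closest earlier result. It needs almost a full derivative of smoothing, and its Gibbs measure has a density with respect to the free field. It also raises the question of whether singular Gibbs measures can be treated for Schr\"odinger equations. The random tensor theory \cite{DNY2} covers the whole subcritical range for Gaussian data, but is local in time. For fractional NLS on $\T^2$, the known range \cite{WYZZ} stays away from the scaling threshold.

We prove a global result within a logarithm of \eqref{NLS}. On $\T^3=(\R/2\pi\Z)^3$ we consider
\begin{equation}\label{mNLS}
i\partial_tu=(1-\Delta)u+m\,\cN(mu),
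\end{equation}
where $m$ is any Fourier multiplier such that, for some $C_0<\infty$,
\begin{equation}\label{hyp}
0\le m(n)\le\min\big(1,\;C_0(\log(2+|n|))^{-100}\big),\qquad n\in\Z^3 .
\end{equation}
No smallness is assumed, and $m$ may equal $1$ on an arbitrarily large ball. The example $m=\jb\nabla^{1-\alpha}$ is allowed for every $\alpha>1$ and gives a Schr\"odinger counterpart of \cite{LTW}.

\subsection{Construction of the Gibbs measure}
Equation \eqref{mNLS} conserves the $L^2$-norm and the Hamiltonian
\[
H(u)=\tfrac12\|u\|_{H^1}^2+W(mu),\qquad W(v)=\tfrac14\|v\|_{L^4}^4-\tfrac12\|v\|_{L^2}^4 .
\]
For dyadic $N$, let $\pi_N$ be the projection onto the frequencies $|n|_\infty\le N$, and let $E_N$ be its range. On $E_N$ we define the renormalized mass and the truncated Gibbs measure by
\[
\cM_N(u)=\|u\|_{L^2}^2-2\sum_{|n|_\infty\le N}\jb n^{-2},\qquad
d\rho_N=\mathcal Z_N^{-1}e^{-H(u)-\frac12\cM_N(u)^2}du .
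\]
If $m=1$, then $W+\frac12\cM_N^2$ is the Wick ordered energy $\frac14\int{:}|u|^4{:}$ up to a constant. If $m=\jb\nabla^{1-\alpha}$, then the law of $mu$ is the complex fractional $\Phi^4_3$-measure of order $\alpha$, truncated and weighted by a function of $\|u\|_{L^2}$ and $\|mu\|_{L^2}$. Let $\mu$ be the free field, formally $e^{-\frac12\|u\|_{H^1}^2}du$.

\begin{theorem}\label{THM:meas}
Assume \eqref{hyp}.

\textup{(i)} There is a unique probability measure $\rho$ on $\bigcap_{\eta>0}H^{-\frac12-\eta}(\T^3)$ such that
\begin{equation}\label{TV}
\|(\pi_N)_\#\rho-\rho_N\|_{\rm TV}\les(\log 2N)^{-89}.
\end{equation}

\textup{(ii)} If $m(n)\gtrsim\jb n^{-s}$ for some $s<\frac1{16}$, then $\rho$ and $\mu$ are mutually singular.
\end{theorem}

\subsection{Global dynamics}
Let $\Phi^N_t$ be the flow on $E_N$ of
\[
i\partial_tu=(1-\Delta)u+\pi_Nm\,\cN(mu).
\]
It is global and symplectic, and it preserves $\rho_N$. The following is our main result.

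\begin{theorem}\label{THM:main}
Assume \eqref{hyp}. For $\rho$-almost every $u$, the limit
\[
\Phi_tu=\lim_{N\to\infty}\Phi^N_t\pi_Nu\qquad(N\text{ dyadic})
\]
exists in $C([-T_1,T_1];H^{-\frac12-\eta}(\T^3))$ for all $T_1,\eta>0$. Moreover:

\textup{(i)} For all $t,s\in\R$, we have $(\Phi_t)_\#\rho=\rho$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$ holds $\rho$-almost surely.

\textup{(ii)} The limit $\cN(mu):=\lim_K\cN(m\pi_Ku)$ exists in $L^2(\rho;H^{-2})$. With this definition, $t\mapsto\Phi_tu$ almost surely solves \eqref{mNLS} in the sense of distributions.
\end{theorem}

The proof rests on a stability estimate in $L^2$, although the solutions themselves lie half a derivative below $L^2$.

\begin{theorem}\label{THM:lin}
Assume \eqref{hyp}. There are $C_1,T_0>0$ such that, for all dyadic $N\ge2$ and $T\le T_0$,
\[
\rho_N\Big(\sup_{0\le t\le T}\|D\Phi^N_t(u)\|_{L^2\to L^2}>C_1\Big)\le\exp(-T^{-1/8}).
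\]
\end{theorem}

\begin{remark}
The case $m=1$ is not covered. The exponent $100$ is far from optimal, but the method does lose logarithms. As in \eqref{NLS}, the renormalization in \eqref{mNLS} subtracts the actual mass of $mu$, not its mean. This removes the trivial resonances, and we use that fact. For $m\ne1$, replacing this mass by its mean is not a gauge transformation, and we make no claim about the resulting equation or about the Hartree equation.
\end{remark}

Let us describe the proof. The linearized equation has a potential that is quadratic in the solution $u(t)$. If $u(t)$ were a Gaussian free wave, the random tensor estimates of \cite{DNY2} would bound this potential as an operator between Fourier restriction spaces. We prove such a bound for the nonlinear solution itself, in three steps.

\begin{enumerate}
\item Write $\rho_N\propto e^{-\cE}$. Up to a smoother term, $u=(1-\Delta)^{-1}\nabla\cE(u)$. Since $\rho_N$ is invariant, $\nabla\cE(u(t))$ can be integrated by parts at every time $t$. The linearized flow then plays the role of the Gaussian covariance. Thus a bound on the linearized flow gives a bound on the potential, which in turn gives a bound on the linearized flow. An induction on the length of the time interval closes this loop.
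\item The estimates at a fixed time follow from the inequality $\rho_N\le C\nu$, where $\nu$ is uniformly log-concave and $C$ is independent of $N$. We obtain $\nu$ from a convex envelope of the energy. This replaces the variational method \cite{BG} used in \cite{LTW}.
\item To compare the truncations $N$ and $2N$, we interpolate between them and transport the measure by an explicit vector field. The difference of the two equations is large in $L^2$, but after an integration by parts it is paired with first derivatives of the flow through small coefficients.
\end{enumerate}

Several ideas come from elsewhere. Bourgain-Bulut \cite{BB} used invariance as an a priori bound when comparing truncations. Lemma \ref{LEM:stein} adapts the proof of the noncommutative Khintchine inequality by Gaussian integration by parts, as in \cite{Tr}; see \cite{MJ} for Stein's method for random matrices. Integration by parts along Hamiltonian vector fields is the classical KMS condition, studied for PDEs in \cite{AS}. The vector field in the third step is modeled on Polchinski's equation \cite{Po}.

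\subsection{Organization of the paper}
Section \ref{SEC:2} contains the function spaces and two probabilistic lemmas, and Section \ref{SEC:3} the counting estimates. Theorems \ref{THM:meas}, \ref{THM:lin} and \ref{THM:main} are proved in Sections \ref{SEC:4}, \ref{SEC:5} and \ref{SEC:6}, respectively.

\section{Notations and basic lemmas}\label{SEC:2}

The letters $K,M,N$ denote dyadic integers, and $\ell_K=1+\log_2K$. We put $\om=1-\Delta$, $P_1=\pi_1$, and $P_K=\pi_K-\pi_{K/2}$ for $K\ge2$. All Hilbert spaces are regarded as real. Gradients, adjoints and traces refer to $\jb{f,g}=\operatorname{Re}\int f\bar g\,dx$. An unmarked norm is the $L^2_x$-norm or an operator norm. Implicit constants may depend on $C_0$, but never on the truncation. In expressions such as $K^C$, the exponent is an absolute constant.

\subsection{The nonlinearity}
Define
\[
\cQ(f_1,f_2,f_3)=\sum_{\rm cyclic}\big(\bar f_1f_2f_3-2\jb{f_2,f_3}f_1\big).
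\]
Then $\nabla W(v)=\cN(v)=\frac13\cQ(v,v,v)$ and $D\cN(v)=\cQ(v,v,\cdot)$. The form $\jb{\cQ(f_1,f_2,f_3),f_4}$ is symmetric in its four arguments. We also have
\begin{equation}\label{Q}
\cQ(g,\psi,f)=2\big(\operatorname{Re}(g\bar\psi)-\jb{g,\psi}\big)f+g\psi\bar f-2\jb{g,f}\psi-2\jb{\psi,f}g .
\end{equation}
The first coefficient has mean zero, and the second term is antilinear in $f$. Hence, for a real, finitely supported multiplier $b$,
\begin{equation}\label{trace}
\tr\big(b\,\cQ(g,\psi,\cdot)\big)=-4\jb{bg,\psi}.
\end{equation}

\subsection{Fourier restriction norms}
We use a variant of the spaces of \cite{Bo93}. Expand a function on $\T\times\T^3$, where $\T=\R/2\pi\Z$ is the time circle, as
\[
f(t,x)=\sum_{n\in\Z^3,\,j\in\Z}\tilde f(n,j)e^{i(n\cdot x+(j-\jb n^2)t)}.
\]
Let $\varpi_K(j)=\min(\jb j,K^{100})$. For $f$ with values in $E_K$, set
\[
\|f\|_{Y_K}^2=\sum\varpi_K(j)|\tilde f(n,j)|^2,\qquad \|f\|_{Y_K^*}^2=\sum\varpi_K(j)^{-1}|\tilde f(n,j)|^2 .
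\]
We write $f=f^\flat+f^\sharp$, where $f^\flat$ is the part with $|j|\le K^{100}$. The functions with $f=f^\flat$ form a subspace $Y_K^\flat$ of dimension $\les K^{103}$. We have
\begin{equation}\label{flat}
\|f^\flat\|_{L^\infty_tL^2_x}\le\sum_{|j|\le K^{100}}\|\tilde f(\cdot,j)\|_{\ell^2}\les\ell_K^{1/2}\|f\|_{Y_K},\qquad \|f^\sharp\|_{L^2_{t,x}}\les K^{-50}\|f\|_{Y_K}.
\end{equation}
With $K$ fixed by the context, define
\[
\|g\|_\times=\sup_{\psi\in Y^\flat_K,\ \|\psi\|_{Y_K}\le1}\|g\psi\|_{L^2_{t,x}},\qquad
\cW(f_1,f_2,f_3,f_4)=\int_\T\jb{\cQ(f_1,f_2,f_3),f_4}\,dt .
\]

\begin{lemma}\label{LEM:prod}
Let $g$ take values in $E_M$ with $M\le K$. Then
\[
\|g\|_{L^2_{t,x}}\les\|g\|_\times\les\ell_K\|g\|_{L^2_tL^\infty_x}\les\ell_KM^{3/2}\|g\|_{L^2_{t,x}},\qquad
\|g\|_\times\les\ell_KM^{1/2}\|g\|_{Y_K}.
\]
The bilinear form $\cW(g_1,g_2,\cdot,\cdot)$ on $Y^\flat_K$ has norm $\les\ell_K\|g_1\|_\times\|g_2\|_\times$.
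\end{lemma}

\begin{proof}
The first chain follows from the choice $\psi=e^{-it}$, from \eqref{flat}, and from Bernstein's inequality. By \cite{KV}, $\|e^{it\Delta}f\|_{L^4(\T\times\T^3)}\les M^{1/4}\|f\|$ for $f\in E_M$. Galilean invariance and orthogonality of cubes of side $M$ then give $\|e^{it\Delta}f\,e^{it\Delta}f'\|_{L^2_{t,x}}\les M^{1/2}\|f\|\|f'\|$ for all $f'\in L^2$. Summing over the modulations with \eqref{flat} proves the second estimate for $g^\flat$. For $g^\sharp$, use the first chain and \eqref{flat}. The last claim follows from the Cauchy-Schwarz inequality and \eqref{flat}.
\end{proof}

Set $\tn w=\|w\|_{L^\infty_tL^2_x}+\sup_K\ell_K^{-1/2}\|\pi_Kw\|_{Y_K}$.

\begin{lemma}\label{LEM:lin}
Let $i\partial_tw=\om w+f$ on $I=[0,T]$, where $T\le1$ and $f$ takes values in $E_M$. Extend $w$ and $f$ by zero to $\T$. Then
\[
\tn w\les\|w(0)\|+\min\big(\|f\|_{L^1_tL^2_x},\ \ell_M^{1/2}\|f\|_{Y^*_M}\big).
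\]
\end{lemma}

\begin{proof}
We have $\|\int_0^te^{is\om}f\,ds\|\les\sum_j\jb j^{-1}\|\tilde f(\cdot,j)\|_{\ell^2}$ and $\sum_j\varpi_K(j)\jb j^{-2}\les\ell_K$. This gives the bound in $L^\infty_tL^2_x$. Integration by parts on $I$ gives
\[
\|\tilde w(\cdot,j)\|_{\ell^2}\les\jb j^{-1}\big(\|\tilde f(\cdot,j)\|_{\ell^2}+\|w\|_{L^\infty_tL^2_x}\big).
\]
Conclude with $\varpi_K(j)\jb j^{-2}\le\varpi_M(j)^{-1}$, or with $\|\tilde f(\cdot,j)\|_{\ell^2}\les\|f\|_{L^1_tL^2_x}$.
\end{proof}

\subsection{Tools from probability}
Call a probability measure $e^{-U}du$ on $E_N$ \emph{admissible} if $U-\frac14\|u\|_{H^1}^2$ is convex and $U$ is invariant under spatial translations and under $u\mapsto e^{i\vartheta}u$. In the next lemma, Hilbert-Schmidt norms are computed in an orthonormal basis of $H^1$.

\begin{lemma}\label{LEM:conc}
Let $\nu$ be admissible, $p\ge2$, and $f$ a polynomial with values in a Euclidean space. Then
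\[
\|f-\E_\nu f\|_{L^p(\nu)}\les\sqrt p\,\big\|\|Df\|_{\rm HS}\big\|_{L^p(\nu)}.
\]
If $\deg f\le3$, the left-hand side is $\les\sum_{k=1}^3p^{k/2}\|\E_\nu D^kf\|_{\rm HS}$.
\end{lemma}

\begin{proof}
By Caffarelli's theorem \cite{Ca}, $\nu$ is the image of the Gaussian measure proportional to $e^{-\frac14\|u\|_{H^1}^2}$ under a map that is $1$-Lipschitz in $H^1$. Let $g,g'$ be independent samples of this Gaussian measure. The Maurey-Pisier inequality \cite{Pi} states that $\|F(g)-\E F(g)\|_{L^p}\le\frac\pi2\|DF(g)g'\|_{L^p}$, and this gives the first bound. The second follows by iteration, as in \cite{AW}.
\end{proof}

Next, let $\rho\propto e^{-\cE}du$ be a probability measure on a Euclidean space $E$, with $\cE$ smooth. For a vector field $X$, put
\[
\delta(X)=\jb{\nabla\cE,X}-\dv X,\qquad\text{so that}\qquad \E[\varphi\,\delta(X)]=\E\jb{X,\nabla\varphi}.
\]
We view a matrix $\bA$ of vector fields, at each point, as a linear map $x\mapsto\bA[x]$ from $E$ to matrices, and we apply $\delta$ entrywise. With $e$ running over an orthonormal basis of $E$, set
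\[
\sv(\bA)^2=\max\Big(\Big\|\sum_e\bA[e]^*\bA[e]\Big\|,\Big\|\sum_e\bA[e]\bA[e]^*\Big\|\Big),\qquad
\sw(\bA)=\sup_{\|x\|\le1}\|\bA[x]\|\le\sv(\bA).
\]

\begin{lemma}\label{LEM:stein}
Let $Z=\delta(\bA)+Z_0$ be a smooth function with values in $d\times d'$ matrices, and let $\bB=DZ$. Let $\chi\in C_c^\infty(E;[0,1])$, $q\ge1$, $\sigma,\sigma_*>0$, and let $p\ge\log(d+d')$ be an even integer. Suppose that, on $\operatorname{supp}\chi$ and outside an event $\Xi$,
\[
\sv(\bA)\sv(\bB)\le\sigma^2,\qquad \sw(\bA)\sw(\bB)\le\sigma_*^2,\qquad\|Z_0\|\le\sigma .
\]
Let $B$ be an upper bound for $p$, $\sigma_*^{-1}$ and $(\E\|Z_0\|^2)^{1/2}$, and for $\sv(\bA)$ and $\sv(\bB)$ on $\operatorname{supp}\chi$. Then, with an absolute constant $C$,
\[
\rho\big(\|Z\|>C(\sqrt p\,\sigma+q\sigma_*)\big)\le\rho(\chi\ne1)+e^{-q}+B^5\big(\rho(\Xi)^{1/2}+\E\|\nabla\chi\|\big).
\]
\end{lemma}

\begin{proof}
Replacing each matrix $Z$ by $\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$, we may assume that all matrices are symmetric. Let $S=(\tr Z^p)^{1/p}\ge\|Z\|$ and $G=S^{1-p}Z^{p-1}$. By the choice of $p$, we have $\tr|G|\les1$ and $\tr Z^{p-2}\les S^{p-2}$. Also $\tr(ZG)=S$, $\partial_eS=\tr(G\bB[e])$, and
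\[
\partial_eG=S^{1-p}\sum_{j=0}^{p-2}Z^j\bB[e]Z^{p-2-j}-(p-1)S^{-1}G\,\partial_eS .
\]
In an eigenbasis of $Z$, with eigenvalues $z_a$, the Cauchy-Schwarz inequality gives
\[
\sum_e\big|\tr(\bA[e]Z^j\bB[e]Z^{p-2-j})\big|\le\sum_{e,a,b}|\bA[e]_{ab}||\bB[e]_{ab}|(z_a^{p-2}+z_b^{p-2})\le2\sv(\bA)\sv(\bB)\tr Z^{p-2}.
\]
Moreover $\sum_e|\tr(G\bA[e])|^2\les\sw(\bA)^2$, and likewise for $\bB$.

Let $\phi\ge0$ be nondecreasing, Lipschitz, and zero near $0$. Integrating by parts in $\E\tr(\chi\phi(S)GZ)$, we find
\[
\E[\chi\phi(S)S]\les\E\Big[\chi\Big(p\,\sv(\bA)\sv(\bB)\frac{\phi(S)}S+\sw(\bA)\sw(\bB)\phi'(S)+\|Z_0\|\phi(S)\Big)+\sw(\bA)\|\nabla\chi\|\phi(S)\Big].
\]
Take $S_0=C'(\sqrt p\,\sigma+\sigma_*)$ with $C'$ large, and
\[
\phi(S)=\min\big(1,\ e^{-q}(e^{(S-S_0)/\sigma_*}-1)_+\big).
\]
Then $\phi'\le(\phi+e^{-q})/\sigma_*$. Outside $\Xi$, the terms containing $\chi\phi(S)$ are absorbed by half of the left-hand side. Therefore
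\[
S_0\,\E[\chi\phi(S)]\les\sigma_*e^{-q}+B^4\rho(\Xi)^{1/2}+B\,\E\|\nabla\chi\|.
\]
Since $\phi(S)=1$ for $S\ge S_0+(q+1)\sigma_*$, the lemma follows.
\end{proof}

\section{Counting estimates and tensor bounds}\label{SEC:3}

\subsection{Counting estimates}
For $\zeta\in\Z$, let $\Sigma_\zeta$ be the set of $(n_1,\dots,n_4)\in(\Z^3)^4$ such that
\[
n_1-n_2+n_3-n_4=0,\qquad|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2=\zeta,
\]
and either $n_1\notin\{n_2,n_4\}$ or $n_1=n_2=n_3=n_4$. The usual divisor bound loses more than a logarithm, so we count these points without it.

\begin{lemma}\label{LEM:count}
Let $\{a,b,c,d\}=\{1,2,3,4\}$. The following bounds are uniform in $\zeta$ and in the fixed frequencies.

\textup{(i)} For fixed $n_c,n_d$, the set $\Sigma_\zeta$ has $\les M^2$ points with $|n_a|_\infty\le M$.

\textup{(ii)} For fixed $n_d$, it has $\les M_a^2M_b^2$ points with $|n_a|_\infty\le M_a$ and $|n_b|_\infty\le M_b$.
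\end{lemma}

\begin{proof}
The diagonal contributes at most one point, and we discard it. In (i), $n_a$ lies on a sphere if $a-b$ is even. If $a-b$ is odd, it lies on a plane with normal $n_a-n_b\ne0$. This proves (i).

For (ii), we first show that cubes $Q,Q'$ of sides $M\le M'$, in arbitrary positions, satisfy
\begin{equation}\label{dot}
\#\{(k,k')\in Q\times Q':k\ne0,\ k\cdot k'=\zeta'\}\les M^2M'^2 .
\end{equation}
Let $k_0$ be the primitive vector in the direction of $k$. Then $k'$ lies in a translate of a plane lattice of covolume $|k_0|$, so it has $\les M'^2/|k_0|+M'$ possible values. The second term sums to $\les M^3M'$. The vectors $k$ with $|k_0|>M$ contribute $\les M^2$ to $\sum_k|k_0|^{-1}$. Each $k_0$ with $|k_0|\le M$ has $\les M/|k_0|$ multiples in $Q$, and these also contribute $\les M^2$ in total. This proves \eqref{dot}.

By symmetry we may take $d=4$. The vectors $k=n_1-n_4$ and $k'=n_3-n_4=n_2-n_1$ are nonzero, and $2k\cdot k'=-\zeta$. Thus \eqref{dot} settles the case $\{a,b\}=\{1,3\}$. Exchanging $n_1$ and $n_3$ if necessary, we are left with $\{a,b\}=\{1,2\}$.

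If $M_1\le M_2$, then \eqref{dot} applies again.

If $M_1^{1/2}\le M_2<M_1$, note that two solutions with the same $n_1$ give a vector $z=n_2-n_2'\ne0$ with $|z|\les M_2$ and $z\cdot k=0$. By \eqref{dot} applied to $(z,k)$, the number of solutions is $\les M_1^3+M_1^2M_2^2\les M_1^2M_2^2$.

If $M_2<M_1^{1/2}$, fix $n_2$, so that $n_1$ lies on a sphere. By Andrews' theorem \cite{An}, a lattice polytope in $\R^3$ of volume $V>0$ has $\les V^{1/2}$ vertices. So there are $\les M_1^{3/2}$ choices of $n_1$; if they are coplanar, they lie on a circle and there are $\les M_1$. The total is $\les M_2^3M_1^{3/2}\le M_1^2M_2^2$.
\end{proof}

\subsection{Deterministic tensor estimates}
Splitting the arguments of a multilinear form into two groups turns it into a matrix. We write, for example, $\|\cdot\|_{13|24}$ for the operator norm of this matrix. For $M\le K$, let $\cT_M(g)$ be the form
\[
(f_1,f_3,f_4)\mapsto\cW(f_1,g,f_3,f_4)\quad\text{on }\pi_MY^\flat_K\times Y^\flat_K\times Y^\flat_K,
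\]
regarded as a matrix through the splitting $13|4$.

\begin{lemma}\label{LEM:tensor}
Let $M,M'\le K$.

\textup{(i)} On $\pi_MY^\flat_K\times\pi_{M'}Y_K\times Y^\flat_K\times Y^\flat_K$, we have $\|\cW\|_{123|4}+\|\cW\|_{13|24}\les\ell_K^2MM'$.

\textup{(ii)} For $g\in L^2(\T;E_K)$, we have $\|\cT_M(g)\|\les\ell_KM\|g\|_\times$.
\end{lemma}

\begin{proof}
(i) The coefficient of $\hat v(n_1)\overline{\hat v(n_2)}\hat v(n_3)\overline{\hat v(n_4)}$ in $4W(v)$ is
\[
\ind_{n_1-n_2+n_3-n_4=0}\,(1-\ind_{n_1=n_2}-\ind_{n_1=n_4}).
\]
Take real and imaginary parts in the normalized Fourier basis, and fix the modulations $j_1,\dots,j_4$. The corresponding block of $\cW$ is bounded entrywise by a sum of $O(1)$ tensors $\prod_l\varpi_K(j_l)^{-1/2}\ind_{\Sigma_\zeta}$, with their indices permuted. By Schur's test and Lemma \ref{LEM:count}, each indicator has norm $\les MM'$ for both splittings. The block vanishes unless $|j_2|\les K^{100}$. Finally, the squared norm of a block matrix is at most the sum of the squared norms of its blocks, and $\sum_{|j|\les K^{100}}\varpi_K(j)^{-1}\les\ell_K$.

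(ii) Fix a unit vector $\psi=f_4$. We must bound the Hilbert-Schmidt norm of the form $\int\jb{\cQ(g,\psi,f_1),f_3}dt$. Fix $j_1,j_3$ and use \eqref{Q}. For the first two terms, the matrix entries are space-time Fourier coefficients of functions with $L^2$-norm $\les\|g\|_\times$. As in Lemma \ref{LEM:count}(i), each coefficient occurs $\les M^2$ times; here we use that the first function has spatial mean zero. By Minkowski's inequality, the last two terms have Hilbert-Schmidt norm $\les\int\|g\|\|\psi\|dt\les\|g\|_\times$. Summing the squares over $j_1,j_3$ with their weights completes the proof.
\end{proof}

\section{On the Gibbs measures}\label{SEC:4}

\subsection{Moment bounds}

\begin{lemma}\label{LEM:mom}
Let $\nu$ be admissible, $v=mu$ and $p\ge2$. Write $\|\cdot\|_p$ for the norm of $L^p(\nu)$. For every trigonometric polynomial $\phi$,
\begin{gather}
\|\jb{u,\phi}\|_p\les p^{1/2}\|\phi\|_{H^{-1}},\qquad\|\jb{\cN(v),\phi}\|_p\les p^{3/2}\|\phi\|,\label{m1}\\
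\|\jb{v^2,\phi}\|_p+\big\|\jb{|v|^2-\|v\|^2,\phi}\big\|_p\les p\Big(\sum_k\frac{|\hat\phi(k)|^2}{\jb k(\log(2+|k|))^{200}}\Big)^{1/2},\label{m2}\\
\big\|\|P_Ku\|^2-\E_\nu\|P_Ku\|^2\big\|_p\les pK^{-1/2}.\label{m3}
\end{gather}
Moreover, $\|\jb{\cN(v)-\cN(\pi_Kv),\phi}\|_2\to0$ as $K\to\infty$, uniformly in $N$ and $\nu$.
\end{lemma}

\begin{proof}
By the symmetries of $\nu$, the fields $u$, $v^2$, $|v|^2-\|v\|^2$ and $\cN(v)$ have mean zero. By \eqref{Q}, $\E_\nu D\cN(v)$ is the multiplier $-2\E_\nu|\hat v(n)|^2$. We apply Lemma \ref{LEM:conc}. With $c(n)=\jb n^{-2}(\log(2+|n|))^{-200}$, the derivatives of top order are controlled by
\[
c*c(k)\les\jb k^{-1}(\log(2+|k|))^{-200},\qquad c*c*c\les1,\qquad\sum_{|n|\sim K}\jb n^{-4}\les K^{-1}.
\]
In the last claim, the mean of the first derivative vanishes once $\phi\in E_K$. The third derivative gives a tail of the convergent sum $c*c*c$.
\end{proof}

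For $f\in E_K$ we have $\|f\|_{L^\infty}\les K^{3/r}\|f\|_{L^r}$, uniformly in $r\ge2$. Taking $r=p+\ell_K$ turns pointwise moment bounds into bounds in $L^\infty_x$. In particular, for any multiplier with $|b|\les1$,
\begin{equation}\label{sup}
\big\|\|b\pi_Ku\|_{L^\infty}\big\|_p\les(p+\ell_K)^{1/2}K^{1/2},\qquad
\big\|\|b\pi_K\cN(v)\|_{L^\infty}\big\|_p\les(p+\ell_K)^{3/2}K^{3/2}.
\end{equation}
In the same way, \eqref{hyp}, \eqref{m1} and \eqref{m2} give $\E_\nu\mathsf R\les1$ for
\[
\mathsf R(u)=\|u\|_{H^{-3/4}}+\|v\|_{B^{-1/2}_{\infty,1}}+\|v^2\|_{B^{-1}_{\infty,1}}+\big\||v|^2-\|v\|^2\big\|_{B^{-1}_{\infty,1}} .
\]
Fix $R_*\ge1$ such that $\nu(\mathsf R>R_*)\le\frac14$ for all $N$ and all admissible $\nu$.

\subsection{Domination by a log-concave measure}
In this subsection we write $\cM=\cM_N$, and
\[
V(u)=W(mu)+\tfrac7{16}\cM(u)^2,\qquad\|u\|_\Lambda^2=\|u\|_{H^1}^2+\Lambda\|u\|^2,\qquad G=\{\mathsf R\le R_*,\ |\cM|\le\Lambda/8\}.
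\]

\begin{lemma}\label{LEM:tangent}
If $\Lambda$ is large in terms of $R_*$, then for all $u\in G$ and $w\in E_N$,
\[
V(u+w)-V(u)-\jb{\nabla V(u),w}\ge-\tfrac14\|w\|_\Lambda^2 .
\]
\end{lemma}

\begin{proof}
Put $v=mu$, $z=mw$ and $\beta=\|w\|_{H^1}^{3/4}\|w\|^{1/4}$. The terms of degree two, three and four in $w$ are
\begin{align*}
V_2&=\int(|v|^2-\|v\|^2)|z|^2+\tfrac12\jb{v^2,z^2}-2\jb{v,z}^2+\tfrac74\jb{u,w}^2+\tfrac78\cM\|w\|^2,\\
V_3&=\jb{v,|z|^2z}-2\jb{v,z}\|z\|^2+\tfrac74\jb{u,w}\|w\|^2,\\
V_4&=\tfrac14\|z\|_{L^4}^4-\tfrac12\|z\|^4+\tfrac7{16}\|w\|^4\ \ge\ \tfrac18\|z\|_{L^4}^4+\tfrac1{16}\|w\|^4 .
\end{align*}
Both $|\jb{u,w}|$ and $|\jb{v,z}|$ are at most $R_*\beta$. The functions $z^2$ and $|z|^2$ have norm $\les\beta^2$ in $W^{1,1}\subset B^1_{1,\infty}$. Interpolation between $L^1$ and $W^{1,1}$ gives
\[
\||z|^2z\|_{B^{1/2}_{1,\infty}}\les\|z\|_{L^4}^2\|z\|^{1/2}\|z\|_{H^1}^{1/2}\le\|z\|_{L^4}^2\,\beta .
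\]
By duality, $V_2\ge-CR_*^2\beta^2-\frac\Lambda8\|w\|^2$ and $|V_3|\les R_*\beta V_4^{1/2}$. The sum is therefore at least $-C'R_*^2\beta^2-\frac\Lambda8\|w\|^2$. Young's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{PROP:dom}
For each $N$ there is an admissible measure $\nu$ with $\rho_N\les\nu$ and $|\E_\nu\cM|\les1$. In particular, \eqref{m1}, \eqref{m3}, \eqref{sup} and the last claim of Lemma \ref{LEM:mom} hold for $\rho_N$, and $\|\cM\|_{L^p(\rho_N)}\les p$.
\end{proposition}

\begin{proof}
For $0\le\lambda\le1$, let
\[
U_\lambda=\tfrac12\|u\|_\Lambda^2+\lambda V,\qquad\widetilde U_\lambda=\tfrac14\|u\|_\Lambda^2+\operatorname{conv}\big(\tfrac14\|u\|_\Lambda^2+\lambda V\big),
\]
where $\operatorname{conv}$ is the convex envelope. Let $\mu_\lambda\propto e^{-U_\lambda}$ and $\nu_\lambda\propto e^{-\widetilde U_\lambda}$ be the associated probability measures. Then $\nu_\lambda$ is admissible. We have $\widetilde U_\lambda\le U_\lambda$, with equality on $G$ by Lemma \ref{LEM:tangent}. Hence
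\[
\mu_\lambda\le\nu_\lambda/\nu_\lambda(G).
\]

Let $a(\lambda)=\E_{\nu_\lambda}\cM$. At each $u$, the envelope is an infimum of affine functions of $\lambda$. It is thus concave and upper semicontinuous on $[0,1]$, and so continuous. For fixed $N$ the function $V$ is bounded below, so $a$ is continuous by dominated convergence. Since
\begin{equation}\label{Lam}
\sum_n\jb n^{-2}(\jb n^2+\Lambda)^{-1}\les\Lambda^{-1/2},
\end{equation}
we have $|a(0)|\les\Lambda^{1/2}$.

Suppose that $|a(\lambda)|\le\Lambda/16$. By \eqref{m3}, $\cM$ has variance $\les1$ under $\nu_\lambda$. For large $\Lambda$ it follows that $\nu_\lambda(G)\ge\frac12$, and so $\mu_\lambda\le2\nu_\lambda$. Integration by parts against the vector field $(\om+\Lambda)^{-1}u$ gives
\[
\E_{\mu_\lambda}\cM=a(0)-\lambda\,\E_{\mu_\lambda}\big\langle m\cN(mu)+\tfrac74\cM u,\ (\om+\Lambda)^{-1}u\big\rangle .
\]
By \eqref{m1}, the term with $\cN$ is $\les\sum_nm(n)\jb n^{-3}\les1$. By \eqref{Lam}, the term with $\cM$ is $\les\Lambda\cdot\Lambda^{-1/2}$. Also $|\E_{\mu_\lambda}\cM-a(\lambda)|\le2\E_{\nu_\lambda}|\cM-a(\lambda)|\les1$. Thus $|a(\lambda)|\les\Lambda^{1/2}$, with a constant independent of $\Lambda$. Fix $\Lambda$ so large that this implies $|a(\lambda)|\le\Lambda/32$. By continuity, $|a(1)|\le\Lambda/32$ and $\mu_1\le2\nu_1$.

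Finally, $\rho_N\propto\exp(\frac\Lambda2\cM-\frac1{16}\cM^2)\mu_1$. The weight is at most $e^{\Lambda^2}$, and by Jensen's inequality its $\mu_1$-mean is at least $e^{-C\Lambda^2}$. Take $\nu=\nu_1$.
\end{proof}

\subsection{Interpolation between two truncations}\label{SUB:int}
For $0\le\ta\le1$, we work on $E_{2N}$ with
\[
m_\ta=m(\pi_N+\ta P_{2N}),\qquad v=m_\ta u,\qquad H=\tfrac12\|u\|_{H^1}^2+W(v),\qquad\cE=H+\tfrac12\cM^2,
\]
where now $\cM=\cM_{2N}$. Thus
\begin{equation}\label{gradE}
\nabla\cE=\om u+m_\ta\cN(v)+2\cM u .
\end{equation}
Let $\rho^\ta\propto e^{-\cE}$, with expectation $\E_\ta$. Let $\Phi^\ta_t$ be the flow of $\partial_tu=-i\nabla H$. It is symplectic and preserves $\cE$ and $\rho^\ta$. We have $\rho^1=\rho_{2N}$, $\Phi^1=\Phi^{2N}$ and $\pi_N\Phi^0_t=\Phi^N_t\pi_N$, where the superscripts $0$ and $1$ refer to $\ta$. Since $m_\ta$ satisfies \eqref{hyp}, Proposition \ref{PROP:dom} applies to $\rho^\ta$.

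Put $\dot m=mP_{2N}$ and define
\begin{gather*}
X=-\om^{-1}\dot m\,\cN(v),\qquad\cR_0=\partial_\ta H+\jb{X,\nabla H}=-\ta\|\om^{-1/2}\dot m\,\cN(v)\|^2,\\
\cR=\partial_\ta H+\delta(X)=\cR_0+2\cM\jb{X,u}-\dv X,\qquad\cD=\partial_\ta+\jb{X,\nabla}.
\end{gather*}
For smooth, compactly supported $\Psi(\ta,u)$, integration by parts gives
\begin{equation}\label{deriv}
\frac d{d\ta}\E_\ta\Psi=\E_\ta[\cD\Psi]-\Cov_\ta(\cR,\Psi).
\end{equation}
The field $X$ takes values in the range of $P_{2N}$. Hence \eqref{deriv} also holds, with $\cD\Psi=0$, when $\Psi$ is a bounded measurable function of $\pi_Nu$.

\begin{lemma}\label{LEM:R}
Let $\eps_N=\ell_N^{-90}$. There are numbers $c_\ta$ such that each of
\[
\cR_0-c_\ta,\qquad\cR-c_\ta,\qquad\|X\|,\qquad\|\nabla\dv X\|,\qquad\|DX\|(1+|\cM|\|u\|)
\]
has norm $\les\eps_N$ in $L^p(\rho^\ta)$ for $2\le p\le8\ell_N^2$.
\end{lemma}

\begin{proof}
Let $\nu$ be the admissible measure that dominates $\rho^\ta$. It suffices to estimate the norms in $L^p(\nu)$. By \eqref{sup},
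\[
\|D^2\cR_0\|_{L^2\to L^2}\les\ell_N^{-200}N^{-2}\|v\|_{L^\infty}^4+\|v\|_{L^\infty}\|\om^{-1}\dot m^2\cN(v)\|_{L^\infty}
\]
has $L^p(\nu)$-norm $\les\ell_N^{-196}$. Since $\sum\jb n^{-4}<\infty$, this operator norm controls the Hilbert-Schmidt norm of $D^2\cR_0$ with respect to $H^1$. The gradient of $\cR_0$ is odd and so has mean zero. Two applications of Lemma \ref{LEM:conc} give the first bound, with $c_\ta=\E_\nu\cR_0$.

By \eqref{sup}, $\|X\|$ has $L^p$-norm $\les\ell_N^{-97}N^{-1/2}$, so $\cM\jb{X,u}$ has $L^p$-norm $\les\ell_N^{-94}$. The other bounds gain a power of $N$. Indeed, $\|DX\|\les N^{-2}\|v\|_{L^\infty}^2$, and $\dv X=4\ta\|\om^{-1/2}\dot mv\|^2$ by \eqref{trace}.
\end{proof}

Let $B$ be an event that depends only on $\pi_Nu$. By \eqref{deriv} and Lemma \ref{LEM:R}, we have $|\frac d{d\ta}\rho^\ta(B)|\les\eps_N\rho^\ta(B)^{1-1/p}$ with $p=2\ell_N^2$. Since $x^{1-1/p}\le ex+e^{1-p}$, Gronwall's inequality gives
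\begin{equation}\label{events}
|\rho^\ta(B)-\rho^0(B)|\les\eps_N,\qquad\rho^\ta(B)\les\rho^0(B)+e^{-\ell_N^2}.
\end{equation}

\subsection{Proof of Theorem \ref{THM:meas}}
(i) Let $\bar\rho=\rho_N\otimes(P_{2N})_\#\mu$, and write $\cM=\cM_N(\pi_Nu)+\cM'$. Then $\rho^0\propto e^{-F}\bar\rho$ with $F=\cM_N\cM'+\frac12\cM'^2$. Integration by parts against $\om^{-1}P_{2N}u$ gives
\[
\E_0\cM'=-2\E_0\big[\cM\jb{u,\om^{-1}P_{2N}u}\big]=O(N^{-1}).
\]
By \eqref{m3}, $\cM'$ therefore has $L^2$-norm $\les N^{-1/2}$ under $\rho^0$, as it does under $\bar\rho$. The two relative entropies of these measures add up to $\E_{\bar\rho}F-\E_0F\les N^{-1/2}$. Pinsker's inequality and \eqref{events} now give
\[
\|(\pi_N)_\#\rho_{2N}-\rho_N\|_{\rm TV}\les\eps_N .
\]
So for each $N$, the measures $(\pi_N)_\#\rho_{N'}$ converge in total variation as $N'\to\infty$. The limits are consistent and define a measure $\rho$ satisfying \eqref{TV}, which determines it. By Fatou's lemma, $\E_\rho|\hat u(n)|^2\les\jb n^{-2}$. This gives the claim on the support.

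(ii) Take $\ta=1$ and consider $\jb{X,\nabla H}=\jb{X,\om u}+\cR_0$. We use the standard identity
\[
\E\,\delta(X)^2=\E\big[\jb{X,D^2\cE\,X}+\tr\big((DX)^2\big)\big].
\]
With the bounds in the proof of Lemma \ref{LEM:R}, it shows that $\jb{X,\nabla H}$ has norm $\les N^{1/2}\ell_N^C$ in $L^2(\rho_{2N})$. The measure $(\pi_{2N})_\#\mu$ is admissible, and the same identity for this measure shows that $\jb{X,\om u}$ has norm $\les N^{1/2}\ell_N^C$ in $L^2(\mu)$. Under $\mu$, the variance of $\cR_0$ is $\les1$, while Wick's theorem gives $-\E_\mu\cR_0\gtrsim N^{1-8s}$. Choose $\frac12<\gamma<1-8s$. The event $\{\jb{X,\nabla H}<-N^\gamma\}$ has $\mu$-probability tending to $1$. By \eqref{TV}, its $\rho$-probability tends to $0$. \qed

\section{Stability of the truncated dynamics}\label{SEC:5}

We keep the setting of Subsection \ref{SUB:int}, and all estimates are uniform in $N$ and $\ta$. Write $u(t)=\Phi^\ta_tu$ and $\Gamma_t=D\Phi^\ta_t(u)$. The multipliers $b_M=\ell_M^{100}mP_M$ are uniformly bounded and do not depend on $\ta$. For $I=[0,T]$ with $T\le1$, set
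\[
\bu_M=\ind_I\,b_Mu(\cdot),\qquad(\cU x)(t)=\ind_I\,\Gamma_tx,\qquad(\cU'x)(t)=\ind_I\,(\Gamma_t^{-1})^*x .
\]
Since $\Gamma_t$ is symplectic,
\begin{equation}\label{sympl}
(\Gamma_t^{-1})^*=-i\,\Gamma_t\,i,\qquad\text{and hence}\qquad\cU'=-i\,\cU\,i .
\end{equation}

\subsection{A deterministic criterion}
Let $\kappa>0$ be a small constant. For $K\le2N$, let $\cG_K(T)$ be the set of initial data such that
\begin{equation}\label{good}
\int_I\|\pi_Ku(t)\|^4dt\le\kappa^2K^{10},\qquad
\max_{K_2\le K_1\le K}\|\cW(\bu_{K_1},\bu_{K_2},\cdot,\cdot)\|_{Y^\flat_K\times Y^\flat_K}\le\kappa\,\ell_K^{90}.
\end{equation}
Let $\cS(T)$ be the set where \eqref{good} holds for all $K\le2N$ with $2\kappa$ in place of $\kappa$. It is compact, by conservation of mass.

\begin{lemma}\label{LEM:det}
If $\kappa$ is small enough, there is $C_1\ge1$ such that $\tn{\cU x}\le C_1\|x\|$ on $\cS(T)$.
\end{lemma}

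\begin{proof}
On $I$, the function $w=\cU x$ solves $i\partial_tw=\om w+m_\ta\cQ(v,v,m_\ta w)$. Insert projections $P_{K_1},\dots,P_{K_4}$ on the three inputs and on the output, and let $K=\max K_l$. Split $\pi_Kw=w^\flat+w^\sharp$ at scale $K$. Let $f_1$ and $f_2$ be the two resulting forcing terms, restricted to $I$.

Each $m_\ta P_M$ is $\ell_M^{-100}b_M$ times a number in $[0,1]$. The second bound in \eqref{good} therefore gives
\[
\|f_1^\flat\|_{Y^*_K}\les\kappa\,\ell_K^{-10}\|w^\flat\|_{Y_K}\le\kappa\,\ell_K^{-19/2}\tn w .
\]
Bernstein's inequality, \eqref{flat} and the first bound in \eqref{good} give
\[
\|f_1^\sharp\|_{Y_K^*}+\|f_2\|_{L^1_tL^2_x}\les K^{-47}\ell_K\|\pi_Ku\|^2_{L^4_IL^2_x}\tn w\les\kappa K^{-40}\tn w .
\]
There are $\les\ell_K^3$ quadruples with maximum $K$. By Lemma \ref{LEM:lin}, $\tn w$ is finite and
\[
\tn w\les\|x\|+\kappa\sum_K\ell_K^{-6}\,\tn w .
\]
The last term is absorbed for small $\kappa$.
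\end{proof}

We fix this $\kappa$, and build a smooth cutoff to \eqref{good}. Let $\mathbf y_K$ be the vector formed by the integral in \eqref{good} and the matrix entries of the bilinear forms in \eqref{good}. It has $\les K^C$ components. Each has the form
\begin{equation}\label{y}
y=\int_IF_t(u(t))\,dt,
\end{equation}
where $F_t$ is a polynomial of degree at most four in $\pi_Ku$, independent of $N$ and $\ta$, with coefficients $\les K^C$. By mollification we choose smooth functions $\psi_K$ with values in $[0,1]$ and the following properties. The function $\psi_K$ equals $1$ near the set of vectors allowed by \eqref{good}, it is supported in the set allowed with $2\kappa$, and its first two derivatives are $\les K^C$. Put
\[
\chi_T=\prod_{K\le2N}\psi_K(\mathbf y_K).
\]
This function is supported in $\cS(T)$, where $\|D\mathbf y_K\|\les K^C$ by Lemma \ref{LEM:det}. Hence
\begin{equation}\label{chi}
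\ind_{\{\chi_T\ne1\}}+\|\nabla\chi_T\|\les\sum_KK^C\,\ind_{\cG_K(T)^c}.
\end{equation}

\subsection{The random operator estimate}

\begin{proposition}\label{PROP:good}
There is $T_0>0$ such that, for all dyadic $T\le T_0$ and all $K\le2N$,
\begin{equation}\label{tail}
\rho^\ta(\cG_K(T)^c)\le\exp(-T^{-1/8}-\ell_K^2).
\end{equation}
\end{proposition}

The next lemma is the inductive step.

\begin{lemma}\label{LEM:step}
Suppose that \eqref{tail} holds for $T=h$ and all frequencies. Let $q=h^{-1/8}$, and let $K_2\le K_1\le K\le 2N$ with $8\ell_K^2\le q$. Then, for $I=[0,h]$,
\[
\|\cW(\bu_{K_1},\bu_{K_2},\cdot,\cdot)\|_{Y_K^\flat\times Y^\flat_K}\les\ell_K^6
\]
outside an event of probability $\les(K/h)^Ce^{-q/4}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_K$. We apply Lemma \ref{LEM:stein} twice, with $\chi=\chi_h$ and $p\sim\ell$. By \eqref{chi} and the hypothesis,
\[
\rho^\ta(\chi\ne1)+\E_\ta\|\nabla\chi\|\les e^{-q}.
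\]
By Lemma \ref{LEM:det} and \eqref{sympl}, the following holds on $\cS(h)$. The maps $\pi_K\cU$ and $\pi_K\cU'$ from $E_{2N}$ to $Y_K$ have norm $\les\ell^{1/2}$. For $M\le K$ and $\|x\|\le1$, Lemma \ref{LEM:prod} then gives
\begin{equation}\label{Ux}
\|b_M\cU x\|_\times+M^2\|\om^{-1}b_M\cU'x\|_\times\les\ell^2\min(h^{1/2}M^{3/2},M^{1/2})\le\ell^2h^{1/4}M .
\end{equation}
In both applications, the crude bound $B$ can be taken $\les(K/h)^C$. This follows from \eqref{Ux}, the first bound in \eqref{good}, and \eqref{sup}.

\smallskip\noindent\textbf{Step 1: Decomposition of the solution.}
By \eqref{gradE},
\begin{equation}\label{dec}
\bu_M=\ind_I\,\om^{-1}b_M\nabla\cE(u(t))-\br_M,\qquad\br_M=\ind_I\,\om^{-1}b_M\big(m_\ta\cN(v)+2\cM u\big)(t).
\end{equation}
We use invariance, Minkowski's inequality, and Proposition \ref{PROP:dom} with moments of order $q$. Since $h^{1/2}q^2=h^{1/4}$, Markov's inequality and Lemma \ref{LEM:prod} give
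\begin{equation}\label{ur}
\|\bu_M\|_\times\les\ell h^{1/4}M^{1/2},\qquad\|\br_M\|_\times\les\ell h^{1/4}M^{-1/2}\qquad\text{for all }M\le K,
\end{equation}
outside an event $\Xi_1$ of probability $\les\ell e^{-q}$.

The flow preserves $\rho^\ta$. Therefore $\delta(a)\circ\Phi^\ta_t=\delta(\Gamma_t^{-1}\,a\circ\Phi^\ta_t)$ for every smooth vector field $a$, as one sees by testing both sides. For a family $a_t$ of vector fields, this gives
\begin{equation}\label{IBP}
\int_I\jb{\nabla\cE,a_t}(u(t))\,dt=\delta(\bA)+\int_I(\dv a_t)(u(t))\,dt,\qquad\bA[x]=\int\jb{\cU'x,a_t(u(t))}\,dt .
\end{equation}

\smallskip\noindent\textbf{Step 2: Tensors that are linear in the solution.}
Let $M,M'\le K$ and $Z=\cT_M(\bu_{M'})$. We use \eqref{dec} and \eqref{IBP}, with vector fields $a_t$ that do not depend on $u$. This gives $Z=\delta(\bA)+Z_0$ and $DZ=\bB$, where
\[
\bA[x]=\cT_M(\om^{-1}b_{M'}\cU'x),\qquad\bB[x]=\cT_M(b_{M'}\cU x),\qquad Z_0=-\cT_M(\br_{M'}).
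\]
The two norms in the definition of $\sv$ correspond to the splittings $123|4$ and $13|24$. On $\cS(h)$, Lemma \ref{LEM:tensor} and \eqref{Ux} thus give
\[
\sv(\bB)+M'^2\sv(\bA)\les\ell^3MM',\qquad\sw(\bB)+M'^2\sw(\bA)\les\ell^3h^{1/4}MM' .
\]
Outside $\Xi_1$ we have $\|Z_0\|\les\ell^2M$. Apply Lemma \ref{LEM:stein} with $\sigma\sim\ell^3M$ and $\sigma_*=h^{1/4}\sigma$. Since $qh^{1/4}\le1$, we obtain
\begin{equation}\label{T}
\|\cT_M(\bu_{M'})\|\les\ell^4M\qquad\text{for all }M,M'\le K,
\end{equation}
outside an event $\Xi_2\supset\Xi_1$ of probability $\les(K/h)^Ce^{-q/2}$.

\smallskip\noindent\textbf{Step 3: The quadratic operator.}
Let $Z=\cW(\bu_{K_1},\bu_{K_2},\cdot,\cdot)$. We apply \eqref{dec} to the factor with the higher frequency $K_1$. For the entry $(\phi,\psi)$, the vector field in \eqref{IBP} is
\[
a_t(u)=\om^{-1}b_{K_1}\cQ(b_{K_2}u,\phi(t),\psi(t)).
\]
By \eqref{trace}, $\dv a_t=-4\jb{\om^{-1}b_{K_1}b_{K_2}\phi(t),\psi(t)}$. Hence $Z=\delta(\bA)+Z_0$ and $DZ=\bB$, where
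\begin{gather*}
\bA[x]=\cW(\om^{-1}b_{K_1}\cU'x,\bu_{K_2},\cdot,\cdot),\qquad\|Z_0\|\les1+\ell\|\br_{K_1}\|_\times\|\bu_{K_2}\|_\times,\\
\bB[x]=\cW(b_{K_1}\cU x,\bu_{K_2},\cdot,\cdot)+\cW(b_{K_2}\cU x,\bu_{K_1},\cdot,\cdot).
\end{gather*}
We work on $\cS(h)\setminus\Xi_2$. Since $K_2\le K_1$, Lemma \ref{LEM:prod}, \eqref{Ux} and \eqref{ur} give
\[
\|Z_0\|\les\ell^3,\qquad\sw(\bB)+K_1^2\sw(\bA)\les\ell^4h^{1/4}K_1 .
\]

To bound $\sv$, consider a term $\cW(b_M\cU x,\bu_{M'},\cdot,\cdot)$ with $M,M'\le K_1$. These matrices are symmetric, so $\sv$ is the norm for the splitting $(x,\phi)\,|\,\psi$. By \eqref{T}, the part with $(b_M\cU x)^\flat$ contributes $\les\ell^{1/2}\|\cT_M(\bu_{M'})\|\les\ell^5K_1$. For the other part, and for unit vectors $x$ and $\psi$, \eqref{flat} gives
\[
|\cW((b_M\cU x)^\sharp,\bu_{M'},\phi,\psi)|\les K^{-50}\ell\,\|\bu_{M'}\|_\times\|\phi\|_{L^\infty_{t,x}} .
\]
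Over the normalized Fourier basis of $Y^\flat_K$ we have $\sum_\phi\|\phi\|^2_{L^\infty_{t,x}}\les K^3\ell$, so this part contributes $\les1$. The same argument applies to $\bA$. Thus
\[
\sv(\bB)+K_1^2\sv(\bA)\les\ell^5K_1 .
\]
Lemma \ref{LEM:stein} with $\sigma\sim\ell^5$, $\sigma_*=h^{1/4}\sigma$ and $\Xi=\Xi_2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:good}]
Let $q_0=T^{-1/8}+\ell_K^2$. By invariance, \eqref{sup} and Lemma \ref{LEM:prod}, outside an event of probability $\frac12e^{-q_0}$ the two quantities in \eqref{good} are
\[
\les TK^2q_0^2\qquad\text{and}\qquad\les\ell_K^3TKq_0,
\]
respectively. If $T_0$ is small, this gives the first bound in \eqref{good} for all $K$, and the second for $K\le T^{-1/2}$. In particular, \eqref{tail} holds for all $K$ when $T\le\min(T_0,(2N)^{-2})$.

We now argue by induction on dyadic $T$. Assume \eqref{tail} for all smaller dyadic times, and let $K>T^{-1/2}$. Choose a dyadic $h$ with $8q_0\le h^{-1/8}\le16q_0$. Then $h<T$ and $T/h\les\ell_K^{16}$. Divide $[0,T]$ into intervals of length $h$. The bilinear form in \eqref{good} is the sum of the forms associated with these intervals. Their norms all have the same law, because $\rho^\ta$ is invariant and time translations are isometries of $Y^\flat_K$.

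By Lemma \ref{LEM:step}, the maximum in \eqref{good} is therefore $\les\ell_K^{22}$ outside an event of probability $\les(Kq_0)^Ce^{-2q_0}$. Recall that $K>T_0^{-1/2}$ and $q_0\ge\max(\ell_K^2,T_0^{-1/8})$. If $T_0$ is small, independently of $N$, the maximum is at most $\kappa\ell_K^{90}$ and the probability is at most $\frac12e^{-q_0}$.
\end{proof}

Theorem \ref{THM:lin} follows from Lemma \ref{LEM:det} and Proposition \ref{PROP:good} with $\ta=1$, since $\sum_Ke^{-\ell_K^2}\le1$.

\section{Global convergence and invariance of the Gibbs measure}\label{SEC:6}

Fix an integer $T_1$ and a dyadic $T\le T_0$. In the comparison estimates, constants may depend on both. Define
\[
\chi^\ta=\prod_a\chi_T\circ\Phi^\ta_{aT},\qquad\cS^\ta=\bigcap_a(\Phi^\ta_{aT})^{-1}\cS(T),
\]
where $a$ runs over the integers with $-T_1\le aT<T_1$. By Lemma \ref{LEM:det} and \eqref{sympl},
\begin{equation}\label{Lip}
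\|\Gamma_t\|+\|\Gamma_t^{-1}\|\les1\qquad\text{on }\cS^\ta,\text{ for }|t|\le T_1 .
\end{equation}

\subsection{Comparison of two truncations}
For a polynomial $F$ on $E_{2N}$ that does not depend on $\ta$, put
\[
[F]=\|\nabla F\|_{L^4(\rho^\ta)}+\|\jb{i\nabla F,\nabla\cE}\|_{L^4(\rho^\ta)} .
\]
By \eqref{gradE} and Proposition \ref{PROP:dom}, the polynomials in \eqref{y} satisfy $[F_t]\les K^C$. The real and imaginary parts of $\hat u(n)$ satisfy $[F]\les\jb n$.

\begin{lemma}\label{LEM:resp}
If $\varphi$ is smooth and supported in $\cS^\ta$, and $|t|\le T_1$, then
\[
\big|\E_\ta[\varphi\,\cD(F\circ\Phi^\ta_t)]\big|\les\eps_N\,[F]\,\|\varphi\|_{W^{1,2}(\rho^\ta)} .
\]
\end{lemma}

\begin{proof}
We omit $\ta$. Let $Y=-i\nabla H$. The function $z=\cD\Phi_t-X\circ\Phi_t$ vanishes at $t=0$ and solves
\[
\partial_tz=DY(\Phi_t)z+\mathcal B\circ\Phi_t,\qquad\mathcal B=\partial_\ta Y+DY\,X-DX\,Y .
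\]
Hence, with $g_s=F\circ\Phi_{t-s}$,
\[
\cD(F\circ\Phi_t)=\jb{\nabla F,X}\circ\Phi_t+\int_0^t\jb{\nabla g_s,\mathcal B}\circ\Phi_s\,ds .
\]
The first term is bounded by Lemma \ref{LEM:R}. By invariance, it remains to bound $\E[\varphi_s\jb{\nabla g_s,\mathcal B}]$, where $\varphi_s=\varphi\circ\Phi_{-s}$.

Differentiating the definition of $\cR_0$ gives $\nabla\cR_0=\nabla\partial_\ta H+D^2H\,X+DX^*\nabla H$. With $r=\cR_0-c_\ta$, it follows that
\[
\mathcal B=-i\nabla r+\cA\nabla\cE-2\cM\,\cA u,\qquad\cA=i\,DX^*+DX\,i .
\]
The matrix $\cA$ is antisymmetric, and $\sum_e(\partial_e\cA)e=i\nabla\dv X$. We integrate the first two terms by parts. The second derivatives of $g_s$ cancel by antisymmetry, and we obtain
\begin{align*}
\E[\varphi_s\jb{\nabla g_s,\mathcal B}]={}&\E\Big[r\big(\varphi_s\jb{i\nabla g_s,\nabla\cE}-\jb{i\nabla g_s,\nabla\varphi_s}\big)\Big]\\
&+\E\big\langle\nabla g_s,\ \cA\nabla\varphi_s+\varphi_s(i\nabla\dv X-2\cM\cA u)\big\rangle .
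\end{align*}
The flow is symplectic and preserves $\cE$, so $\jb{i\nabla g_s,\nabla\cE}=\jb{i\nabla F,\nabla\cE}\circ\Phi_{t-s}$. On the support of $\varphi_s$, \eqref{Lip} gives
\[
\|\nabla g_s\|\les\|\nabla F\|\circ\Phi_{t-s},\qquad\|\nabla\varphi_s\|\les\|\nabla\varphi\|\circ\Phi_{-s}.
\]
H\"older's inequality, invariance and Lemma \ref{LEM:R} with $p=4$ finish the proof.
\end{proof}

Write $\chi^{(2N)}$ for $\chi^\ta$ at $\ta=1$, and $u_N(t)=\Phi^N_t\pi_Nu$. Both $\chi^{(N)}$ and $u_N$ are functions of $\pi_Nu$.

\begin{proposition}\label{PROP:cauchy}
For $N\ge2$,
\[
\E_{\rho_{2N}}\Big[|\chi^{(2N)}-\chi^{(N)}|^2+\|\chi^{(2N)}u_{2N}-\chi^{(N)}u_N\|^2_{L^2([-T_1,T_1];H^{-3})}\Big]\les\eps_N .
\]
\end{proposition}

\begin{proof}
Fix $|t|\le T_1$ and $|n|_\infty\le N$. Let $F$ be $1$, $\operatorname{Re}\hat u(n)$ or $\operatorname{Im}\hat u(n)$. Set
\[
f^\ta=\chi^\ta\,F\circ\Phi^\ta_t,\qquad f_N=\chi^{(N)}F(u_N(t)).
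\]
It suffices to prove $\E_1(f^1-f_N)^2\les\jb n\eps_N$. Indeed, we can then sum over $n$ with weight $\jb n^{-6}$ and integrate in $t$. The modes with $|n|_\infty>N$ contribute $\les N^{-5}$.

By \eqref{chi}, \eqref{tail} and \eqref{Lip}, we have $\|f^\ta\|_{W^{1,4}(\rho^\ta)}\les1$. The same argument gives $\|f_N\|_{W^{1,4}(\rho^0)}\les1$; here we use Lemma \ref{LEM:det} for $\Phi^N$ and Proposition \ref{PROP:good} with $\ta=0$. The function $f_N$ depends only on $\pi_Nu$, and $|f_N|+\|\nabla f_N\|\les N^C$ everywhere. The second bound in \eqref{events} therefore yields $\|f_N\|_{W^{1,4}(\rho^\ta)}\les1$ for all $\ta$.

The functions $f^0$ and $f_N$ differ only by the cutoffs at frequency $2N$. By \eqref{tail}, $\E_0(f^0-f_N)^2\les e^{-\ell_N^2/2}\les\eps_N$. By \eqref{deriv},
\[
\frac d{d\ta}\E_\ta(f^\ta-f_N)^2=2\E_\ta\big[(f^\ta-f_N)\,\cD f^\ta\big]-\Cov_\ta\big(\cR,(f^\ta-f_N)^2\big).
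\]
The covariance is $\les\eps_N$ by Lemma \ref{LEM:R}. We expand $\cD f^\ta$ by the chain rule.

When $\cD$ falls on $F\circ\Phi^\ta_t$, Lemma \ref{LEM:resp} with $\varphi=(f^\ta-f_N)\chi^\ta$ gives the bound $\jb n\eps_N$.

Otherwise $\cD$ falls on a component of $\mathbf y_K\circ\Phi^\ta_{aT}$. By \eqref{y}, this component is a time integral of functions to which Lemma \ref{LEM:resp} applies. The corresponding $\varphi$ is the product of $(f^\ta-f_N)F\circ\Phi^\ta_t$, a first derivative of $\psi_K$, and the remaining cutoffs. It is supported in $\cS^\ta$, and it vanishes with its gradient when $u(aT)\in\cG_K(T)$. By H\"older's inequality and \eqref{tail}, $\|\varphi\|_{W^{1,2}(\rho^\ta)}\les K^Ce^{-\ell_K^2/16}$. All these terms together are $\les\eps_N\sum_KK^Ce^{-\ell_K^2/16}\les\eps_N$.

Integrating in $\ta$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{THM:main}}
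Let $u$ have law $\rho$. Time norms are taken on $[-T_1,T_1]$. The errors in \eqref{TV} are summable over dyadic $N$, so in the Borel-Cantelli lemma we may compute probabilities with the truncated measures.

\smallskip\noindent\textbf{Convergence.}
By invariance and \eqref{m1}, for each $p<\infty$ the norms of $P_Ku_N$ and $\partial_tP_Ku_N$ in $L^p(\rho_N;L^p_tL^2_x)$ are $\les_pK^{1/2}$ and $\les_pK^{5/2}$. Interpolation in time bounds $P_Ku_N$ in $L^p(\rho_N;C_tL^2_x)$ by $C_pK^{1/2+2/p}$. Thus
\[
\Theta_N=\|u_N\|_{C_tH^{-\frac12-\eta}}+\|\partial_tu_N\|_{L^2_tH^{-3}}
\]
has all its moments under $\rho_N$ bounded uniformly in $N$. For each $\eta'>0$, it follows that almost surely $\Theta_N\le\ell_N^{\eta'}$ for large $N$.

By Proposition \ref{PROP:cauchy}, almost surely for large $N$,
\[
|\chi^{(2N)}-\chi^{(N)}|+\|\chi^{(2N)}u_{2N}-\chi^{(N)}u_N\|_{L^2_tH^{-3}}\le\ell_N^{-40}.
\]
So $\chi^{(N)}$ has a limit $\chi^{(\infty)}$. On the event $\{\chi^{(\infty)}>0\}$ we get $\|u_{2N}-u_N\|_{L^2_tH^{-3}}=O(\ell_N^{-39})$. Interpolating with the bound on the time derivatives gives $\|u_{2N}-u_N\|_{C_tH^{-3}}=O(\ell_N^{-19})$. Hence $u_N$ converges in $C_tH^{-3}$ at the rate $O(\ell_N^{-18})$.

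By Fatou's lemma, $\liminf\Theta_N<\infty$ almost surely, so the limit lies in $L^\infty_tH^{-\frac12-\eta}$. Interpolating once more, with $\eta'$ small in terms of $\eta$, we obtain convergence in $C_tH^{-\frac12-2\eta}$. Finally, \eqref{tail} and \eqref{TV} give
\[
\rho(\chi^{(\infty)}=0)\le1-\E_\rho\chi^{(\infty)}\le2T_1T^{-1}\exp(-T^{-1/8}).
\]
Letting $T\to0$ proves almost sure convergence. Since $T_1$ and $\eta$ are arbitrary, $\Phi_t$ is defined for all $t$.

\smallskip\noindent\textbf{Invariance and the group property.}
Let $G$ be a bounded continuous function of finitely many Fourier modes, and put $G^t_N=G\circ\Phi^N_t\pi_N$. By \eqref{TV} and the invariance of $\rho_N$,
\[
\E_\rho[G\circ\Phi_t]=\lim_N\E_{\rho_N}G^t_N=\lim_N\E_{\rho_N}G=\E_\rho G .
\]
So $\rho$ is invariant. For $M\le N$, the same two facts give
\[
\E_\rho\big|G^{t+s}_N-G^t_M\circ\Phi^N_s\pi_N\big|=\E_\rho|G^t_N-G^t_M|+o(1)\qquad\text{as }N\to\infty.
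\]
The function $G^t_M$ is continuous and depends on finitely many modes. Letting $N\to\infty$, and then $M\to\infty$ with the help of invariance, we find $G\circ\Phi_{t+s}=G\circ\Phi_t\circ\Phi_s$ almost surely. This proves (i).

\smallskip\noindent\textbf{The equation.}
By Proposition \ref{PROP:dom}, \eqref{TV} and Fatou's lemma, the Fourier coefficients of $\cN(m\pi_Ku)$ are uniformly bounded in $L^2(\rho)$, and each is a Cauchy sequence in $K$. Hence $\cN(m\pi_Ku)$ converges in $L^2(\rho;H^{-2})$.

Consider one Fourier mode of the integrated equation for $u_N$, and replace $\cN(mu_N)$ by $\cN(m\pi_Ku_N)$. By invariance and the last claim of Lemma \ref{LEM:mom}, the error tends to zero in $L^2(\rho_N;C_t)$ as $K\to\infty$, uniformly in $N$. Let $N\to\infty$, using \eqref{TV} and the convergence of $u_N$. Then let $K\to\infty$, using the invariance of $\rho$. Almost surely, for all $t$,
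\[
\Phi_tu=u-i\int_0^t\big(\om\,\Phi_su+m\,\cN(m\Phi_su)\big)\,ds\qquad\text{in }H^{-3}(\T^3).
\]
This proves (ii). \qed

\end{document}
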